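# Doubly exponential bounds for pluricanonical maps and Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $|mK_X|$ is birational for every smooth complex projective $n$-fold $X$ of general type and every $m\ge 2^{2^{14n}}$. For $\epsilon$-lc Fano $n$-folds, we bound the anticanonical volume, its inverse, the inverse of the alpha invariant, and the local Cartier indices by $(2/\epsilon)^{2^{14n}}$. This makes the theorem of Hacon–McKernan, Takayama and Tsuji and Birkar's boundedness theorem effective in all dimensions. The bounds are optimal up to the constant $14$.

## 1. Introduction

We work over $\mathbb C$. For $n\ge1$ and $0<\epsilon\le1$, put
$$\Theta=\Theta(n,\epsilon)=(2/\epsilon)^{2^{14n}}.$$

**Theorem A.** *Let $(X,B)$ be a projective $\epsilon$-lc pair of dimension $n$. Let $N$ be a nef and big $\mathbb Q$-Cartier integral Weil divisor such that $N-(K_X+B)$ is nef. Then $|mN|$ defines a birational map for every integer $m\ge\Theta$, and $N^n\ge1/\Theta$.*

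This applies to weak Fano varieties and to polarised Calabi–Yau pairs. Applied to the canonical divisor of a minimal model [BCHM], it gives the following.

**Corollary B.** *Let $X$ be a smooth projective $n$-fold of general type. Then $|mK_X|$ defines a birational map for every $m\ge2^{2^{14n}}$, and $\operatorname{vol}(K_X)\ge2^{-2^{14n}}$.*

**Theorem C.** *Let $X$ be a projective $\epsilon$-lc $n$-fold with $-K_X$ nef and big. Then:*

1. *$1/\Theta\le(-K_X)^n\le\Theta$;*
2. *$\operatorname{lct}(X;D)\ge1/\Theta$ for every effective $D\sim_{\mathbb Q}-K_X$;*
3. *every $\mathbb Q$-Cartier integral Weil divisor has Cartier index at most $\Theta$ at every point.*

In particular $\lfloor\Theta\rfloor!\,K_X$ is Cartier. If $X$ is Fano, Kollár's effective base point freeness and very ampleness lemma [Ko1] then embed $X$ with explicitly bounded degree. This is an effective form of the Borisov–Alexeev–Borisov (BAB) conjecture. Our proof uses neither boundedness of complements nor any ACC theorem.

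### Previous results

*General type.* Hacon–McKernan [HM], Takayama [Ta] and Tsuji [Ts] proved that there is a least $r_n$ such that $|mK_X|$ is birational for all $m\ge r_n$ and all $n$-folds of general type. Explicit bounds are known for $n\le3$; see [CC] and, for recent work on threefolds, [BDY2]. To our knowledge none was known for any $n\ge4$ (see [Ch, Problem 1.1]).

Esser–Totaro–Wang [ETW, Theorem 1.1] proved $r_n\ge2^{2^{(n-2)/2}}$ and found volumes below $2^{-2^{n/2}}$. They state the expectation that the true growth is doubly exponential. Corollary B confirms it:
$$\tfrac n2-1\le\log_2\log_2r_n\le14n.$$

*Fano and polarised varieties.* Birkar proved the BAB conjecture [Bi1, Bi2] and, under a weaker hypothesis, the qualitative form of Theorem A [Bi3]. His constants are not explicit. He also gave explicit volume bounds for $\epsilon$-lc Fano threefolds and canonical Fano fourfolds [Bi4]. Bie–Yu [BY] proved the sharp bound $3528$ for $\mathbb Q$-factorial Gorenstein canonical Fano fourfolds of Picard number one.

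In all dimensions, Bie–Du–Yu [BDY1] proved $(-K_X)^n\le C_n\epsilon^{-(2^n-n-1)}$. Their exponent is optimal, but $C_n$ comes from BAB and is not explicit. We know of no earlier explicit volume bound for terminal Fano $n$-folds with $n\ge5$.

Doubly exponential constants are necessary in Theorem C. Let $s_1,s_2,\ldots=2,3,7,43,\ldots$ be Sylvester's sequence and put $q=2(s_n-1)$. The canonical Fano variety $\mathbb P(1,1,q/s_{n-1},\ldots,q/s_1)$ has volume $q^2/2$, alpha invariant $1/q$, and a Weil divisor of local index $q/2$. Fano varieties of doubly exponentially small volume are constructed in [ETW]. We do not determine the exact extremal values.

### The method

Let $M$ be essentially the smallest multiple of the polarisation that defines a birational map. Then $X$ is covered by curves of bounded $M$-degree. Repeatedly taking the quotient by transverse curves of least degree gives a tower of rational fibrations (§4).

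If the least transverse degree jumps at some level, then the normal class of that fibration is very small (§5). Unless the fibration is almost holomorphic, this produces a very singular divisor on a leaf. An explicit threshold estimate (§3) limits how singular that divisor can be, and so bounds the jump (§6). Finally, the threshold bound controls local Cartier indices, and these give effective nonvanishing (§7).

Several ingredients adapt earlier ideas.

- The projection method of §3 is due to Jiao [Ji] and was developed in [BDY1]. We prove a version with a separate height for each coordinate, which keeps the top exponent linear in $n$.
- Lemma 4.3 uses the product lemma of Nadel and Campana [Na, Ca].
- The jet filtration of §5 is a leafwise version of the one in [LZ, BY]. The use of exceptional divisors on a leaf follows [JLL, BY].
- Comparing a minimal birational system with small covering subvarieties goes back to [Bi1].

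## 2. Conventions and standard facts

We follow [KM]. Boundaries are effective $\mathbb Q$-divisors, and $A_{X,B}$ denotes log discrepancy. A pair is $\epsilon$-lc if $A_{X,B}(E)\ge\epsilon$ for every prime divisor $E$ on or over $X$. For a big divisor $M$, put
$$\alpha(X,B;M)=\inf\{\operatorname{lct}(X,B;D):0\le D\sim_{\mathbb Q}M\}.$$
We write $D\preceq D'$ if $D'-D$ is pseudoeffective. Such a relation persists on very general members of a covering family. We often suppress pullbacks. For nef $M$, let $\sigma(M)$ be the Seshadri constant at a very general point.

**(S1)** Let $M$ be nef on a normal projective $k$-fold $Y$. If $H_l\preceq c_lM$ are nef divisors on a resolution, with $c_l\ge0$, then $H_1\cdots H_k\le c_1\cdots c_kM^k$. To see this, replace one factor at a time.

For $f_l\in\mathbb C(Y)^*$, let $\deg(f_1,\ldots,f_k)$ be the degree of the induced map to $(\mathbb P^1)^k$, or zero if it is not dominant. Suppose that the zero divisor or the polar divisor of each $f_l$ is at most an effective $\mathbb Q$-Cartier divisor $G_l\preceq c_lM$. The same then holds on every resolution, so
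$$\deg(f_1,\ldots,f_k)\le c_1\cdots c_kM^k.$$

**(S2)** On a smooth projective variety $T$, a divisor is pseudoeffective if and only if it is nonnegative on all covering families of curves [BDPP]. If $H$ is nef and $C$ is an irreducible curve with $K_T\cdot C<0$, then each point of $C$ lies on a rational curve of $H$-degree at most $2\dim T\,(H\cdot C)/(-K_T\cdot C)$ ([MM], [Ko2, II.5.8]). Consequently, if all curves through a very general point have $H$-degree at least $d>0$, then
$$-K_T\preceq\frac{2\dim T}{d}H.$$

**(S3)** If $M$ is nef and $M^k\cdot Y\ge(kc)^k$ for all $k\ge1$ and all $k$-dimensional subvarieties $Y$ through a very general point, then $\sigma(M)\ge c$ [EKL, Theorem 3.1].

**(S4)** Let $(X,B)$ be projective klt of dimension $n$, and let $D$ be a $\mathbb Q$-Cartier integral Weil divisor. If $D-(K_X+B)$ is nef with $\sigma(D-K_X-B)>2n$, then $|D|$ is birational. This is Kawamata–Viehweg vanishing on the blowup of two very general points. Conversely, if $D$ is nef and $|D|$ is birational, then $\sigma(D)\ge1$ and $D^n\ge1$.

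## 3. A threshold estimate for function fields

Let $K$ be a finite extension of $\mathbb C(x_1,\ldots,x_k)$. A *valuation* will mean the trivial valuation or a positive rational multiple of a divisorial valuation $\operatorname{ord}_E$. Valuations in this sense restrict to valuations in this sense on subfields.

A *form* is an expression $\omega=g\,dx_1\wedge\cdots\wedge dx_k$ with coefficient $g\in K^*_{\mathbb Q}=K^*\otimes\mathbb Q$. Put
$$A_\omega(c\operatorname{ord}_E)=c\,(1+\operatorname{ord}_E\omega),$$
with value zero at the trivial valuation. We call $\omega$ *$\epsilon$-lc* if $A_\omega(\operatorname{ord}_E)\ge\epsilon$ for all $E$. It suffices to check this for the prime divisors on one smooth projective model where $\operatorname{div}\omega$ has simple normal crossing (snc) support. By the Hurwitz formula, $A_\omega$ is compatible with finite extensions of $K$.

For $f\in K^*$, define the heights
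$$h_j(f)=\frac{\deg(x_1,\ldots,x_{j-1},f,x_{j+1},\ldots,x_k)}{\deg(x_1,\ldots,x_k)}=\sum_wn_w\max(0,-w(f)).$$
Here $w$ runs over the places of $K$ as a one-variable function field over $\mathbb C(x_i:i\ne j)$, and $n_w$ is the degree of $w$ divided by $\deg(x_1,\ldots,x_k)$. These are the usual absolute Weil heights. They extend to seminorms on $K^*_{\mathbb Q}$. They are unchanged by finite extension, by conjugation, and by adjoining a further variable.

Let $\Sigma\subset\overline K^*$ be finite and Galois-stable, with elementary symmetric functions $e_i$. The Newton polygon gives $\min_{z\in\Sigma}u(z)=\min_iu(e_i)/i$ for every valuation $u$, extended arbitrarily to $\overline K$. Hence there are finitely many $f_i\in K^*$ and an integer $b\ge1$ with
$$\min_{z\in\Sigma}u(z)=\tfrac1b\min_iu(f_i)\qquad\text{for all }u.\tag{3.1}$$

**Lemma 3.1.** *Let $\mathbb C(x_1,\ldots,x_k)\subset K'\subset K$ with $[K:K']\le\delta$. Let $\omega$ be a form on $K$ with coefficient $g$, and let $v$ be a valuation of $K$. There is a form $\omega'$ on $K'$, with coefficient $g'$, such that $A_{\omega'}(v|_{K'})\le A_\omega(v)$ and $h_j(g')\le\delta h_j(g)$ for all $j$. If $\omega$ is $\epsilon$-lc, then $\omega'$ is $\epsilon/\delta$-lc.*

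*Proof.* Apply (3.1) to the conjugates of a power of $g$. We obtain $g'\in K'^*_{\mathbb Q}$ such that
$$u(g')\ge\min_{v'|u}v'(g)$$
for every valuation $u$ of $K'$, with equality for $u=v|_{K'}$. The equality gives the first assertion. Summing the inequality over places gives the second. The inequality also gives the third, since ramification indices are at most $\delta$. ∎

**Lemma 3.2.** *Let $K=K'(x)$, where $x=x_1$ and $K'$ is finite over $\mathbb C(x_2,\ldots,x_k)$. Put $\eta=dx_2\wedge\cdots\wedge dx_k$. Let $\omega=g\,dx\wedge\eta$ with $h_1(g)\le d$. Assume that $A_\omega(\operatorname{ord}_E)>0$ whenever $\operatorname{ord}_E$ is trivial on $K'$. For each valuation $v$ of $K$ there is a form $\omega'=g'\eta$ on $K'$ such that:*

1. *$A_{\omega'}(v|_{K'})\le A_\omega(v)$;*
2. *if $\omega$ is $\epsilon$-lc, then $\omega'$ is $\epsilon^2/(4d^2)$-lc;*
3. *$h_i(g')\le9d\,h_i(g)$ for $i\ge2$.*

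*Proof.* **Step 1: the minimum over a fibre.** Write $g^m=cG/F$, with $m\ge1$, $c\in K'^*$, and $F,G\in K'[x]$ monic and coprime. Let $\mathcal P$ and $\mathcal N$ be the multisets of roots of $F$ and $G$. The positivity assumption says that each element of $\mathcal P$ has multiplicity less than $m$, and that $m+|\mathcal N|<|\mathcal P|$. Also $|\mathcal P|\le md$, so $d>1$.

Extend a valuation $u$ of $K'$ to $\overline{K'}$. The valuations of $K$ over $u$ are the restrictions of the Gauss valuations
$$v_{a,r}\Big(\sum c_l(x-a)^l\Big)=\min_l\big(u(c_l)+lr\big),\qquad a\in\overline{K'},\ r\in\mathbb Q.$$
The valuation $v_{a,r}$ depends only on $r$ and the disc $\mathbb D=\{z:u(z-a)\ge r\}$.

We have $A_{dx\wedge\eta}(v_{a,r})=A_\eta(u)+r$. For trivial $u$ this is immediate. Otherwise, pass to a finite extension of $K'$ and change $x$ to $(x-a)/z$ with $u(z)=r$. Therefore
$$mA_\omega(v_{a,r})=mA_\eta(u)+u(c)+mr+\sum_{q\in\mathcal N}\min(r,u(a-q))-\sum_{p\in\mathcal P}\min(r,u(a-p)).\tag{3.2}$$
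As a function of $r$, $A_\omega(v_{a,r})$ is piecewise linear and $d$-Lipschitz, and tends to $+\infty$ at both ends. It is increasing wherever the disc misses $\mathcal P$. Hence
$$\psi(u)=\min_{a,r}A_\omega(v_{a,r})$$
is attained. At a minimum the left slope is nonpositive, so a minimising disc satisfies
$$|\mathcal P\cap\mathbb D|\ge m+|\mathcal N\cap\mathbb D|.\tag{3.3}$$

**Step 2: a lower bound for $\psi$.** Suppose that $\omega$ is $\epsilon$-lc and that $u$ has value group $\mathbb Z$. Let $(\mathbb D,r)$ be minimising. The conjugates of $\mathbb D$ over the henselisation of $K'$ are disjoint, so by (3.3) there are at most $d$ of them.

Let $a$ be the average of $\mathcal P\cap\mathbb D$. It lies in $\mathbb D$, because the residue characteristic is zero, and it is fixed by the stabiliser of $\mathbb D$. So the value group of $K'(a)$ is $\frac1e\mathbb Z$ with $e\le d$.

By Dirichlet's theorem there are an integer $1\le l\le2d/\epsilon$ and $r'\in\frac1{el}\mathbb Z$ with $el\,|r-r'|\le\epsilon/(2d)$. The values of $v_{a,r'}$ on $K^*$ lie in $\frac1{el}\mathbb Z$. Thus
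$$\epsilon\le el\,A_\omega(v_{a,r'})\le el\,\psi(u)+\epsilon/2,$$
and $\psi(u)\ge\epsilon^2/(4d^2)$.

**Step 3: a majorant of $\psi$.** Put $u_0=v|_{K'}$. Fix a minimising $(\mathbb D_0,r_0)$ for $u_0$, and put $j=|\mathcal N\cap\mathbb D_0|$. For $a\in\mathcal P$ and any $u$, define:

- $\mu_a(u)$, the sum of the $|\mathcal P|-m-j$ smallest of the numbers $u(a-p)$, $p\in\mathcal P$;
- $\nu_a(u)$, the sum of the $|\mathcal N|-j$ smallest of the numbers $u(a-q)$, $q\in\mathcal N$.

Both are finite. In (3.2), take $r$ to be the $(m+j)$-th largest of the $u(a-p)$, which is also finite. The sum over $\mathcal P$ equals $(m+j)r+\mu_a(u)$, and the sum over $\mathcal N$ is at most $jr+\nu_a(u)$. Hence
$$m\psi(u)\le mA_\eta(u)+u(c)+\nu_a(u)-\mu_a(u).\tag{3.4}$$

Equality holds if $u=u_0$ and $a\in\mathcal P\cap\mathbb D_0$. Indeed, by (3.3) at least $m+j$ of the $u_0(a-p)$ are at least $r_0$. Since the right slope at $r_0$ is nonnegative, at most $m+j$ of them exceed $r_0$. So at $r=r_0$ the two sums are exactly $(m+j)r_0+\mu_a(u_0)$ and $jr_0+\nu_a(u_0)$.

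Now put
$$\Phi_1=\min_{\mathcal S\subset\mathcal P,\ |\mathcal S|=m}\Big(\sum_{a\in\mathcal S}\nu_a+\sum_{a\in\mathcal P\setminus\mathcal S}\mu_a\Big),\qquad\Phi_2=\sum_{a\in\mathcal P}\mu_a.$$
Average (3.4) over $\mathcal S$, and use $|\mathcal P\cap\mathbb D_0|\ge m$. This gives
$$\psi(u)\le\chi(u):=A_\eta(u)+\frac{u(c)}m+\frac{\Phi_1(u)-\Phi_2(u)}{m^2},\qquad\chi(u_0)=\psi(u_0).$$

**Step 4: the form $\omega'$.** Each of $\Phi_1,\Phi_2$ is the minimum of $u$ on a finite Galois-stable set of nonzero products of differences of roots. So (3.1) applies to both. Choose $g_1\in K'^*_{\mathbb Q}$ with $u(g_1)\ge\Phi_1(u)$ for all $u$, with equality at $u_0$.

Write $\Phi_2(u)=\frac1b\min_lu(f_l)$. Put $g_2=(\phi\phi')^{1/(2b)}$, where $\phi,\phi'$ are general $\mathbb C$-linear combinations of the $f_l$. Then $u(g_2)\ge\Phi_2(u)$ for all $u$. Define
$$g'=c^{1/m}(g_1/g_2)^{1/m^2}.$$
We get $A_{\omega'}(u_0)\le\chi(u_0)=\psi(u_0)$, which proves (1).

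For (2), take a smooth projective model on which the system spanned by the $f_l$ has free moving part, and on which its fixed part and the divisors of $c,g_1,\eta$ together have snc support. By Bertini's theorem, $\operatorname{div}\omega'$ has snc support. Along the moving parts of $\phi,\phi'$ we have $A_{\omega'}\ge1/2$. Along every other prime divisor of this model we have $A_{\omega'}\ge\chi\ge\psi$. Now apply Step 2.

**Step 5: heights.** Fix $i\ge2$ and put $h=h_i(g)$. Let $w$ run over the places of $K'$ that define $h_i$, with their Gauss extensions to $K'[x]$. Since $F,G$ are coprime,
$$mh=-\sum_wn_w\min(w(F),w(cG)).$$
As $F,G$ are monic, the product formula shows that each of $h_i(c)$, $-\sum n_ww(F)$ and $-\sum n_ww(G)$ is at most $mh$.

Put $\ell(z)=\max(0,-w(z))$. By Gauss's lemma, $\sum_{z\in\mathcal P\cup\mathcal N}\ell(z)=-w(F)-w(G)$. Also $-w(a-z)\le\ell(a)+\ell(z)$. It follows that
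$$\max(0,-\Phi_1(w),-\Phi_2(w))\le2|\mathcal P|\,(-w(F)-w(G)).$$
Thus $h_i(g_1),h_i(g_2)\le4m^2dh$, and $h_i(g')\le(1+8d)h\le9dh$. ∎

**Proposition 3.3.** *Let $K_j$ be the algebraic closure of $\mathbb C(x_j,\ldots,x_k)$ in $K$, with $K_{k+1}=\mathbb C$. Let $\omega,\tilde\omega$ be forms with coefficients $g,\tilde g$, and assume that $\omega$ is $\epsilon$-lc. Suppose that*
$$\max\big([K_j:K_{j+1}(x_j)],\,h_j(g),\,h_j(\tilde g)\big)\le D_j\qquad(1\le j\le k).$$
*Define*
$$E_0=2/\epsilon,\qquad E_j=(E_{j-1}D_j)^6.\tag{3.5}$$
*Then $(1-s)A_\omega+sA_{\tilde\omega}\ge0$ for $s=E_k^{-2}$.*

*Proof.* Suppose that the inequality fails at $v$. Put $s_j=sE_1\cdots E_j$. Then $s_j\le1$, since $E_1\cdots E_k\le E_k^{6/5}$. For $j=0,\ldots,k$ we construct two forms on $K_{j+1}$, again called $\omega,\tilde\omega$, such that:

- $\omega$ is $1/E_j$-lc;
- both coefficients have $h_i\le E_jD_i$ for $i>j$;
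- $(1-s_j)A_\omega+s_jA_{\tilde\omega}$ is negative at $v|_{K_{j+1}}$.

For $j=k$ this is absurd, because $v|_{\mathbb C}$ is trivial.

The given forms work for $j=0$. To pass from $j-1$ to $j$, write $E=E_{j-1}\ge2$ and $D=D_j$. Apply Lemma 3.1 to both forms, descending to $K_{j+1}(x_j)$. Now $\omega$ is $1/(ED)$-lc and $h_i\le EDD_i$. In particular $h_j\le d:=ED^2$.

On divisors trivial on $K_{j+1}$ we have $|A_\omega-A_{\tilde\omega}|\le2d$. Replace $\tilde g$ by $g^{1-1/E_j}\tilde g^{1/E_j}$. This changes $s_{j-1}$ to $s_j$ and preserves the height bounds. Since $2d/E_j<1/(ED)$, both forms now satisfy the positivity assumption of Lemma 3.2. Apply that lemma to both. The required bounds follow from $4E^4D^6\le E_j$ and $9E^2D^3\le E_j$. ∎

## 4. A tower of fibrations

Sections 4–6 prove the following theorem, and keep its hypotheses.

**Theorem 4.1.** *Let $(X,B)$ be a projective $\mathbb Q$-factorial $\epsilon$-lc pair of dimension $n$. Let $M$ be a semiample integral Weil divisor such that $|M|$ is birational, $\sigma(M)\le4n$, and $K_X+B\sim_{\mathbb Q}\gamma M$ with $0\le\gamma\le1$. Then there is an almost holomorphic fibration $X\dashrightarrow T$, with $0\le\dim T<n$, whose very general fibre $Z$ satisfies*
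$$\alpha(Z,B|_Z;M|_Z)\ge(\epsilon/2)^{2^{10n}}.$$

Let $\varphi$ be the map defined by $|M|$, and let $M'\le M$ be its free moving part on a resolution.

A *fibration* is a subfield $L\supset\mathbb C$ that is algebraically closed in $\mathbb C(X)$. We represent it by a map $p:X\dashrightarrow T$, with $T$ smooth projective. Let $U$ be the normalisation of the graph, with projection $e:U\to X$. The fibration is *almost holomorphic* if the exceptional locus of $e$ does not dominate $T$.

A *leaf* $Z$ is a general fibre of $U\to T$. It is the normalisation of its image in $X$. If $\dim Z=k$, its *volume* is $M^k\cdot Z\ge M'^k\cdot Z\ge1$.

A *covering family* will now mean a smooth projective family of connected curves $\mathcal C\to S$ over a smooth variety, with a dominant generically finite morphism $\mathcal C\to X$. It is *transverse* to $L$ if some element of $L$ is nonconstant on its general member.

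For $L\ne\mathbb C$, let $d(L)\ge1$ be the least $M$-degree of a transverse covering family. The minimum exists because $M$ is $\mathbb Q$-Cartier. Since the Chow scheme has countably many components, every curve through a very general point that is not contracted by $p$ has $M$-degree at least $d(L)$.

Start with $L_0=\mathbb C(X)$. If $L_i\ne\mathbb C$, choose a transverse family $\mathcal C_i$ of degree $d_i=d(L_i)$. Let $L_{i+1}\subsetneq L_i$ consist of the functions that are constant on its general members. This is again a fibration. Write $k_i$ and $w_i$ for the dimension and volume of a leaf of $L_i$. Then $w_0=1$, the $d_i$ are nondecreasing, and the $k_i$ increase strictly from $0$ to $n$.

**Lemma 4.2.** $d_0\le(4n^2)^n$.

*Proof.* A $k$-dimensional subvariety $Y$ through a very general point satisfies $M^k\cdot Y\ge M\cdot M'^{k-1}\cdot Y\ge d_0$. By (S3), $d_0^{1/n}/n\le\sigma(M)\le4n$. ∎

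**Lemma 4.3.** $w_{i+1}\le(n^2d_i)^{k_{i+1}-k_i}\,w_i$.

*Proof.* Put $k=k_{i+1}$. Choose a smooth dense open $X^\circ\subset X$ on which $L_{i+1}$ defines a smooth morphism with irreducible fibres, and over which $\mathcal C_0,\ldots,\mathcal C_i$ are finite étale. Let $\mathcal C_j^\circ$ be the preimage of $X^\circ$.

Call a closed subset of $X^\circ$ *invariant* if its preimage in each $\mathcal C_j^\circ$ is a union of fibres of $\mathcal C_j^\circ\to S_j$. Intersections and irreducible components of invariant sets are invariant.

We claim that an irreducible invariant subvariety through a very general point has dimension at least $k$. Let $s$ be the least dimension of the members of an algebraic family of irreducible invariant subvarieties that sweeps out a dense set. By countability, a very general point lies on none of smaller dimension. Taking intersections, we see that it lies on exactly one of dimension $s$. These subvarieties are therefore the general fibres of a rational map to the Chow variety. That map is constant on the members of $\mathcal C_0,\ldots,\mathcal C_i$, so its coordinate functions lie in $L_{i+1}$. Hence $s\ge k$.

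Let $Z$ be the leaf of $L_{i+1}$ through a very general point $x$, and put $Z^\circ=Z\cap X^\circ$. Let $D\in|lM|_Z|$, with $lM$ Cartier. We show that
$$\operatorname{mult}_xD\le lkd_i.\tag{4.1}$$

Suppose that $x\in Y\subsetneq Z^\circ$, with $Y$ closed and irreducible. By the claim, some component $\widetilde Y$ of its preimage in some $\mathcal C_j^\circ$ is not a union of fibres. The fibres meeting $\widetilde Y$ sweep out an irreducible subvariety $Y'$ with $Y\subsetneq Y'\subset Z^\circ$.

The members of $\mathcal C_j$ that meet $Z^\circ$ form a smooth family, étale over $Z^\circ$. Pull $D$ back to this family, and let $C$ be the member through a general point $y\in\widetilde Y$. The multiplicity along $C$ is $\mu=\operatorname{mult}_{Y'}D$. The normal bundle of $C$ is trivial. So the terms of order $\mu$ in the equation of $D$ are sections of $lM|_C$, not all zero. They vanish at $y$ to order at least $\operatorname{mult}_YD-\mu$. Therefore
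$$\operatorname{mult}_YD\le\operatorname{mult}_{Y'}D+ld_i.$$
Starting from $\{x\}$, we reach $Z^\circ$ in at most $k$ steps. This proves (4.1).

Put $b=k-k_i$. Take a resolution of $Z$ on which $L_i$ defines a morphism. Its fibre $F$ through $x$ has codimension $b$ and trivial normal bundle. Filtering sections by their order along $F$ and using (4.1), we obtain
$$h^0(Z,lM)\le\binom{\lfloor lkd_i\rfloor+b}{b}h^0(F,lM).$$
Letting $l\to\infty$ gives $w_{i+1}\le\binom kb(kd_i)^bw_i\le(n^2d_i)^bw_i$. ∎

## 5. The normal class of a fibration

Fix a fibration $L$ whose leaves have dimension $0<k<n$ and volume $w$. Choose a transcendence basis $t_1,\ldots,t_{n-k}$ of $L$, and put
$$\eta=dt_1\wedge\cdots\wedge dt_{n-k},\qquad V=-\operatorname{div}_X\eta.$$
Here the order of a differential form along a prime divisor is the least order of its coefficients. No component of $V$ dominates $T$. If $\mathcal F\subset T_X$ is the foliation tangent to the leaves, then $K_{\mathcal F}\sim K_X+V$.

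**Proposition 5.1.** *Suppose that $d=d(L)\ge8n^3w^2$. Then*
$$V\preceq\frac{8n^3w^2}{d}M,$$
*and $L$ is generated by functions whose polar divisors on $X$ are $\preceq3n^2w^2M$.*

*Proof.* Choose $r$ such that $|rM|$ is free and defines a birational morphism $\psi$. Choose the model $T$ so that $t\mapsto\psi(Z_t)$ and $t\mapsto\varphi(Z_t)$ extend to morphisms to Hilbert schemes. Let $r^{k+1}H$ and $H'$ be the respective pullbacks of the hyperplane classes of the Chow embeddings. Both are free, and the ratios of sections of $H'$ generate $L$.

For a divisor on $T$, write $p^*$ for pullback to $U$ followed by pushforward to $X$. This operation preserves $\preceq$. We compare $V$ and $p^*H$ in both directions.

**Step 1: bend and break.** Let $R\subset T$ be an irreducible curve through a very general point. Let $X_R$ be the $(k+1)$-fold swept out by the leaves over $R$. Counting the leaves that meet a general linear space of codimension $k+1$ gives
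$$H\cdot R=M^{k+1}\cdot X_R,\qquad H'\cdot R=M'^{k+1}\cdot X_R.$$
So $H'\preceq H$, by (S1) and (S2).

The intersection of $X_R$ with $k$ very general members of $|M'|$ contains a curve through a very general point of $X$ that is not contracted by $p$. Thus $H\cdot R\ge M\cdot M'^k\cdot X_R\ge d$. Taking $K_T=\operatorname{div}_T\eta$, we have $p^*K_T\le-V$. Now (S2) gives
$$V\preceq\frac{2n}{d}\,p^*H.\tag{5.1}$$

**Step 2: jets along the leaves.** Remove a subset of codimension two from $X$, so that $X$ is smooth, $p$ is a morphism, and $\mathcal F$ is a subbundle.

Choose ratios $y_1,\ldots,y_k$ of sections of $M$ that are algebraically independent over $L$. The $dy_i$ give sections of $\mathcal F^*(2M)$ that form a basis at the generic point. So $G=K_{\mathcal F}+2kM$ is linearly equivalent to an effective divisor. Wedging with all but one of the $dy_i$, and multiplying by a nonzero section of $2M$, gives an injection
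$$\mathcal F^*\hookrightarrow\mathcal O(G)^{\oplus k}.$$

For $l\gg0$, let $\mathcal V_l$ be the vector bundle on $T$ whose general fibre is $H^0(\psi(Z_t),\mathcal O(l))$, obtained from the flat family. It is a quotient of the trivial bundle of homogeneous polynomials of degree $l$. Riemann–Roch gives
$$\operatorname{rk}\mathcal V_l=\frac{w(rl)^k}{k!}+O(l^{k-1}),\qquad c_1(\mathcal V_l)\equiv\frac{(rl)^{k+1}}{(k+1)!}H+O(l^k).$$

Taking jets along $\mathcal F$ maps this trivial bundle to the bundles of leafwise jets of $\mathcal O(rlM)$. These maps factor through $p^*\mathcal V_l$ generically, hence everywhere. Their kernels filter $p^*\mathcal V_l$, and the $j$-th graded piece embeds in
$$\operatorname{Sym}^j\mathcal F^*\otimes\mathcal O(rlM),$$
hence in a direct sum of copies of $\mathcal O(jG+rlM)$. If that piece has rank $\rho_j$, its first Chern class is therefore $\preceq\rho_j(jG+rlM)$.

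The map $\varphi$ is an embedding near a general point of a leaf $Z$. So a member of $|rlM|_Z|$ has multiplicity at most $rlM\cdot M'^{k-1}\cdot Z\le rlw$ there. Only $j\le rlw$ occurs, and
$$c_1(p^*\mathcal V_l)\preceq\operatorname{rk}\mathcal V_l\cdot rl\,(M+wG).$$
Let $l\to\infty$. Using $w\ge1$, $K_X\preceq M$ and $k\le n-1$, we obtain
$$p^*H\preceq(k+1)w(M+wG)\preceq nw^2(V+2nM).\tag{5.2}$$

**Step 3: conclusion.** Put $\theta=2n^2w^2/d\le1/2$. By (5.1) and (5.2), $(1-\theta)V\preceq2n\theta M$. Hence $V\preceq4n\theta M\preceq M$, which proves the first assertion. Then (5.2) gives $p^*H'\preceq p^*H\preceq3n^2w^2M$, which proves the second. ∎

The next lemma is a form of [JLL, Proposition 3.5]. We give a direct proof.

**Lemma 5.2.** *If $P\subset U$ is an $e$-exceptional prime divisor that dominates $T$, then $\operatorname{ord}_PV\ge A_X(P)$. In particular, $V|_Z$ is effective on a leaf $Z$.*

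*Proof.* Let $o$ be the generic point of $e(P)$. Since $P\to X\times T$ is finite, we can choose $f_1,\ldots,f_{k-1}\in\mathcal O_{X,o}$ whose residues, together with those of the $t_i$, form a transcendence basis of $\mathbb C(P)$.

Near $o$, take a finite normal cover, étale in codimension one, on which $V=\operatorname{div}h$ and the canonical sheaf has a generator $\omega_0$. Extend $\operatorname{ord}_P$ to this cover, and rescale it to a valuation $v$ with value group $\mathbb Z$. Let $\mathcal O$ be the local ring at its centre, with residue field $\kappa$. Since $P$ is exceptional, $\operatorname{trdeg}_{\mathbb C}\kappa\le n-2$.

Define a derivation $\xi$ by
$$\xi(f)\,\omega_0=h\eta\wedge df_1\wedge\cdots\wedge df_{k-1}\wedge df.$$
It preserves $\mathcal O$, because $h\eta$ is regular in codimension one and $\mathcal O$ is normal. If $v(f)\ne0$, then $\eta\wedge df_1\wedge\cdots\wedge df_{k-1}\wedge df/f$ has a simple pole along $v$. Hence
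$$v(\xi f)=v(f)+\beta,\qquad\text{where }\beta=v(h)-A_{\omega_0}(v).$$
The integer $\beta$ is a positive multiple of $\operatorname{ord}_PV-A_X(P)$.

Suppose that $\beta<0$. For every nonzero $f\in\mathcal O$, some $\xi^jf$ then has value zero. So the Taylor homomorphism
$$\mathcal O\to\kappa[[z]],\qquad f\mapsto\sum_j\overline{\xi^jf}\,z^j/j!$$
is injective. Its extension to fraction fields carries $\xi$ to $d/dz$, and so embeds the field of constants of $\xi$ in $\kappa$. But that field contains the $n-1$ algebraically independent functions $t_i,f_j$. This is a contradiction.

The last assertion follows because $A_X(P)>0$ and no component of $V$ on $X$ dominates $T$. ∎

## 6. Proof of Theorem 4.1

Call an index $i$ of the tower a *gap* if $0<k_i<n$ and $d_i\ge8n^3w_i^2$. Call it *marked* if it is a gap, or $i=0$, or $k_i=n$.

We choose coordinates $x_1,\ldots,x_n$ adapted to the marked levels. For consecutive marked indices $i'<i$, choose a transcendence basis $(x_j)_{k_{i'}<j\le k_i}$ of $L_{i'}/L_i$ whose polar divisors satisfy
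$$(x_j)_\infty\preceq c_jM,\qquad c_j=3n^2w_{i'}^2.$$
This is possible by Proposition 5.1 or, when $i'=0$, by the birationality of $|M|$. For the same $j$, put
$$D_j=w_i\Big(3+2\sum_{l\le k_i}c_l\Big)\prod_{l\le k_i}c_l.$$
Define $E_j$ by (3.5). For marked $i>0$, put $V_i=-\operatorname{div}_X(dx_{k_i+1}\wedge\cdots\wedge dx_n)$, with $V_i=0$ if $k_i=n$. Then $V_i\preceq M$ by Proposition 5.1.

For a leaf $Z$, write $K_U+B_U=e^*(K_X+B)$ and $B_Z=B_U|_Z$. The divisor $B_Z$ may have negative coefficients. By generic smoothness on a log resolution, all log discrepancies of $(Z,B_Z)$ are at least $\epsilon$.

**Claim 1.** *Let $i>0$ be marked, let $k=k_i$, and let $Z$ be a very general leaf of $L_i$. For every effective $\Gamma\sim_{\mathbb Q}M|_Z$ and every prime divisor $F$ on or over $Z$,*
$$\operatorname{ord}_F\Gamma\le E_k^2\,A_{Z,B_Z}(F).$$

*Proof.* Before choosing $Z$, fix finitely many effective divisors $M_\mu\sim_{\mathbb Q}M$ with no common point. Fix also forms $g_\mu\,dx_1\wedge\cdots\wedge dx_n$ with divisors $\gamma M_\mu-B$ on $X$.

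Given $F$, choose $\mu$ with $\operatorname{ord}_F(M_\mu|_Z)=0$, and put $g=g_\mu$. The form $\omega=g\,dx_1\wedge\cdots\wedge dx_k$ on $Z$ has divisor $\gamma M_\mu|_Z-B_Z$. So it is $\epsilon$-lc, and $A_\omega(\operatorname{ord}_F)=A_{Z,B_Z}(F)$.

Choose $f\in\mathbb C(Z)^*_{\mathbb Q}$ with $\operatorname{div}f=M_\mu|_Z-\Gamma$. The claim is the conclusion of Proposition 3.3 for $K=\mathbb C(Z)$ and $\tilde\omega=f\omega$. It remains to check the hypotheses of that proposition.

Fix $j\le k$, and let $a$ be the first marked index with $j\le k_a$. The components of a very general fibre of $(x_{k_a+1},\ldots,x_k)$ on $Z$ are, after normalisation, leaves $Y$ of $L_a$. By multiplicativity of field degrees and (S1),
$$[K_j:K_{j+1}(x_j)]\le[K:K_{k_a+1}(x_1,\ldots,x_{k_a})]=\deg(x_1|_Y,\ldots,x_{k_a}|_Y)\le w_a\prod_{l\le k_a}c_l\le D_j.$$

Since $\operatorname{div}(dx_l)\ge-2(x_l)_\infty$, we have on $X$
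$$\operatorname{div}g\le G:=M_\mu+V_a+2\sum_{l\le k_a}(x_l)_\infty.$$
By Lemma 5.2, $G|_Y$ is effective. So the zero divisors of $g|_Y$ and $fg|_Y$ are both at most the effective $\mathbb Q$-Cartier divisor
$$(G+M_\mu)|_Y\preceq\Big(3+2\sum_{l\le k_a}c_l\Big)M|_Y.$$
The numerator and the denominator in the definition of $h_j$ are sums over the components $Y$. For $g$ and for $fg$, each $Y$ contributes at most $D_j$ to the numerator, by (S1) and homogeneity. Each contributes at least $1$ to the denominator. Hence $h_j(g),h_j(fg)\le D_j$. ∎

**Claim 2.** *If $i$ is a gap and $L_i$ is not almost holomorphic, then $d_i\le8n^3w_i^2E_{k_i}^2$.*

*Proof.* Since $X$ is $\mathbb Q$-factorial, the exceptional locus of $e$ is divisorial. So some exceptional prime divisor $P$ dominates $T$.

Let $\nu>8n^3w_i^2/d_i$ be rational. By Proposition 5.1, $\nu M-V_i$ is big, so it is $\mathbb Q$-linearly equivalent to some $G\ge0$. On a very general leaf $Z$, put $\Gamma=\nu^{-1}(V_i+G)|_Z$, and let $F$ be a component of $P|_Z$. By Lemma 5.2, $\Gamma$ is effective and
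$$\nu\operatorname{ord}_F\Gamma\ge A_X(P)\ge A_{X,B}(P)=A_{Z,B_Z}(F)>0.$$
Claim 1 gives $\nu\ge E_{k_i}^{-2}$. Now let $\nu$ decrease to $8n^3w_i^2/d_i$. ∎

Let $i_*>0$ be the first positive marked index whose fibration is almost holomorphic. It exists because the last fibration maps to a point. Put
$$R=(2/\epsilon)^{4n^2}\ge\max\big(E_0^2,\,8n^5,\,(4n^2)^n\big),\qquad R_k=R^{160^k}.$$

**Claim 3.** *Let $i\le i_*$ be marked, and let $k=k_i$. Then $E_k^2$, $3n^2w_i^2$ and $\prod_{l\le k}c_l$ are at most $R_k$. If $i<i_*$, then also $d_i\le R_k$.*

*Proof.* For $i=0$ this follows from Lemma 4.2. Otherwise let $i'$ be the preceding marked index. Put $k'=k_{i'}$, $b=k-k'$ and $S=R_{k'}$, so that $R_k=S^{160^b}$.

We first show that
$$w_a\le S^{4^{k_a-k'}}\qquad(i'\le a\le i).$$
This holds for $a=i'$. Suppose that it holds for some $a<i$, and put $u=4^{k_a-k'}$. If $a=i'$, then $n^2d_a\le S^2$. Otherwise $a$ is not a gap, so $n^2d_a\le8n^5w_a^2\le S^{1+2u}$. In both cases $n^2d_a\le S^{3u}$. With $\beta=k_{a+1}-k_a$, Lemma 4.3 gives
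$$w_{a+1}\le S^{u(3\beta+1)}\le S^{u4^\beta},$$
as required.

In particular $w_i\le S^{4^b}$. Also $c_l\le S$ for $l\le k$, and $\prod_{l\le k}c_l\le S^{1+b}$. Hence, for $k'<j\le k$,
$$D_j\le S^{4^b+b+3}\le S^{2\cdot4^b}.$$
Since $E_{k'}\le S$, the recurrence (3.5) yields
$$\log_SE_k\le6^b\big(1+\tfrac{12}5\,4^b\big)\le3\cdot24^b.$$
Therefore
$$8n^3w_i^2E_k^2\le S^{1+2\cdot4^b+6\cdot24^b}\le S^{160^b}=R_k.$$
Together with Claim 2, this proves all the assertions. ∎

At level $i_*$, the leaf $Z$ is a fibre of an almost holomorphic map, and $B_Z=B|_Z$. Claims 1 and 3 give $\alpha(Z,B|_Z;M|_Z)\ge1/R_n$. Since $4n^2\cdot160^n\le2^{10n}$, Theorem 4.1 follows. ∎

## 7. Local indices and nonvanishing

An inequality of the following kind can be deduced from [BJ] and [XZ]. We give a proof that does not rely on the theory of complements.

**Lemma 7.1.** *Let $(Z,B)$ be a projective klt pair of dimension $k$, and let $M$ be nef and big. Suppose that a $\mathbb Q$-Cartier integral Weil divisor $D$ has Cartier index $r$ at a closed point $z$. Then*
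$$r\cdot M^k\cdot\alpha(Z,B;M)^k\le k^k.$$

*Proof.* Let $\pi:Y\to Z$ be the index-one cover of $D$ near $z$, with group $\mu_r$. Let $y$ be the unique point over $z$. The pair $(Y,B_Y)$ obtained by pullback is klt, and $\pi_*\mathcal O_Y=\bigoplus_{i=0}^{r-1}\mathcal O_Z(iD)$.

Fix $j\ge1$ and put $\ell=\binom{j+k-1}{k}$. In $\operatorname{Hilb}^\ell(Y)$, take the closure of the locus of ideals $\mathfrak m_x^j$, for $x$ a smooth point. The Hilbert–Chow morphism maps this closure projectively and birationally onto $Y$. Take an equivariant resolution of it, giving $f:Y'\to Y$, such that the reduced fibre $F$ over $y$ is an snc divisor.

The fibre $F$ is connected, and $H^q(F,\mathcal O_F)=0$ for $q>0$. Indeed, $H^q(F,\mathbb C)\to H^q(F,\mathcal O_F)$ is surjective by Hodge theory. It factors through the analytic stalk $(R^qf_*\mathcal O_{Y'})_y$, which vanishes because $Y$ has rational singularities.

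By the holomorphic Lefschetz theorem for projective schemes [BFQ], a generator of $\mu_r$ has a fixed point on $F$. This gives an invariant $\mathfrak m_y$-primary ideal $\mathfrak a$ of colength $\ell$ that is a flat limit of ideals $\mathfrak m_x^j$. By lower semicontinuity of thresholds (inversion of adjunction),
$$\operatorname{lct}_y(Y,B_Y;\mathfrak a)\le k/j.$$

Some eigenspace of $\mathcal O_Y/\mathfrak a$, say the $i$-th, has length at most $\ell/r$. Suppose that $mM$ is Cartier and $h^0(mM+iD)>\ell/r$. Then some nonzero section lies in $\mathfrak a$ near $y$, so its divisor has threshold at most $k/j$ on $(Z,B)$.

As $j\to\infty$ we can take $m=(1+o(1))\,j/(rM^k)^{1/k}$. Fix $m_0$ such that $m_0M-iD$ is $\mathbb Q$-effective for all $0\le i<r$. Then $\alpha(Z,B;M)\le(m+m_0)k/j$. Let $j\to\infty$. ∎

**Lemma 7.2.** *Let $N$ be an ample $\mathbb Q$-Cartier integral Weil divisor on a normal projective $k$-fold $Z$. Suppose that its Cartier index at every point is at most the integer $r$. Then $\chi(Z,\mathcal O_Z(lN))$ does not vanish at $(k+1)r^2$ consecutive integers $l$.*

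*Proof.* On each residue class modulo the global Cartier index of $N$, this function is a polynomial of degree $k$. So it equals a finite sum $\sum_\zeta P_\zeta(l)\zeta^l$ over roots of unity, with $\deg P_\zeta\le k$. If $P_\zeta\ne0$, then the Hilbert series of $\mathcal R=\bigoplus_{l\ge0}H^0(lN)$ has a pole at $\zeta^{-1}$.

Suppose that $\zeta$ has order $q>r$. For each $z\in Z$, there are arbitrarily large multiples $l$ of the local index at $z$ that are not divisible by $q$. For large such $l$, some section of $lN$ does not vanish at $z$. Thus there are finitely many sections with no common zero whose degrees $l_i$ are not divisible by $q$. The ring $\mathcal R$ is finite over the subring they generate. So its Hilbert series has denominator $\prod(1-t^{l_i})$, and $P_\zeta=0$.

There are at most $r^2$ roots of unity of order at most $r$. Hence $\chi(lN)$ satisfies a linear recurrence of order at most $(k+1)r^2$. As it is not eventually zero, the lemma follows. ∎

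## 8. Proofs of the main theorems

Put $Q=(4/\epsilon)^{2^{10n}}$. For $\epsilon/2$-lc pairs of dimension at most $n$, Theorem 4.1 gives the bound $1/Q$. Since $4/\epsilon\le(2/\epsilon)^2$ and $2n(2n+5)\le16^n$,
$$Q^{n(2n+5)}\le\Theta.\tag{8.1}$$

### Proof of Theorem A

After a small modification, $X$ is $\mathbb Q$-factorial [BCHM]. Since $2N-(K_X+B)$ is nef and big, there is a boundary $\Delta\ge B$ such that $(X,\Delta)$ is $\epsilon/2$-lc and $K_X+\Delta\sim_{\mathbb Q}2N$. By the base point free theorem, $N$ is semiample.

Let $m\ge5$ be the least integer such that $|mN|$ is birational. Put $M=mN$ and $r=\lfloor(nQ)^n\rfloor$. We claim that
$$m\le\big((n+1)r^2+2\big)Q.\tag{8.2}$$

We may assume that $m\ge6$. Then $|(m-1)N|$ is not birational, so (S4) gives $\sigma((m-3)N)\le2n$. Hence $\sigma(M)\le4n$. Theorem 4.1 applies to $(X,\Delta)$ with $\gamma=2/m$. It gives a fibre $Z$ of dimension $k\ge1$ with
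$$\alpha(Z,\Delta|_Z;M|_Z)\ge1/Q,\qquad(M|_Z)^k\ge1.$$

As $Z$ is a general fibre of an almost holomorphic map, $N|_Z$ is integral and $K_Z+\Delta|_Z\sim_{\mathbb Q}2N|_Z$. Let $Z\to\bar Z$ be the ample model of $N|_Z$, and denote pushforwards by a bar. Then $\bar N$ is an ample integral Weil divisor, and the morphism is crepant for the pairs. In particular $(\bar Z,\bar\Delta)$ is klt, and both displayed inequalities hold on $\bar Z$.

By Lemma 7.1, $\bar N$ has Cartier index at most $r$ at every point. For $l\ge3$, Kawamata–Viehweg vanishing gives $h^0(l\bar N)=\chi(l\bar N)$. By Lemma 7.2, there is therefore a divisor $D\in|l\bar N|$ for some $3\le l\le(n+1)r^2+2$.

The divisor $\frac mlD\sim_{\mathbb Q}\bar M$ has a coefficient at least $m/l$. Hence $1/Q\le l/m$, which proves (8.2).

By (S4), $\sigma(N)\ge1/m$ and $N^n\ge m^{-n}$. By (S4) again, $|m'N|$ is birational for every $m'\ge2nm+3$. Since $Q\ge2^{2^{10n}}$, (8.2) gives $2nm+3\le Q^{2n+2}$. Thus
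$$|m'N|\text{ is birational for }m'\ge Q^{2n+2},\qquad N^n\ge Q^{-n(2n+2)}.\tag{8.3}$$
The theorem follows from (8.1). ∎

### Proof of Theorem C

**Lemma 8.1.** *Let $(Y,\Delta)$ be a projective $\mathbb Q$-factorial $\epsilon/2$-lc pair of dimension at most $n$, with $K_Y+\Delta\sim_{\mathbb Q}0$. If $E$ is a component of $\Delta$ and $tE\preceq-K_Y$, then $t\le Q$.*

*Proof.* We may assume $t>0$. For small rational $\delta>0$, run a $(K_Y+\Delta-\delta E)$-MMP with scaling. By [BCHM] it ends with a Mori fibre space on which the transform of $E$ is relatively ample. The steps are crepant for $(Y,\Delta)$, so the hypotheses are preserved.

If the base has positive dimension, restrict to a very general fibre, take a small $\mathbb Q$-factorialisation, and use induction on the dimension. We may therefore assume that $Y$ is Fano of Picard number one.

Let $m\ge1$ be least such that $|-mK_Y|$ is birational, and put $M=-mK_Y$. Since $|K_Y+M|$ is not birational, (S4) gives $\sigma(M)\le2\dim Y$. Apply Theorem 4.1 with $\gamma=0$.

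The base of the resulting fibration is a point. Otherwise a nonzero effective divisor, necessarily ample, would miss a positive-dimensional general fibre. Hence $\alpha(Y,\Delta;M)\ge1/Q$. But $M\sim_{\mathbb Q}t'E$ with $t'\ge mt$, so $t\le t'\le Q$. ∎

Now let $X$ be as in Theorem C. Replacing $\epsilon$ by the least log discrepancy of $X$, we may assume that it is rational. We claim that
$$\alpha(X,0;-K_X)\ge\frac{\epsilon}{2Q}\ge Q^{-2}.\tag{8.4}$$
For this claim we may assume that $X$ is $\mathbb Q$-factorial.

Let $0\le D\sim_{\mathbb Q}-K_X$, and let $s$ be the largest number such that $(X,sD)$ is $\epsilon/2$-lc. We must show that $s\ge\epsilon/(2Q)$, and may assume that $s<1$. Choose a prime divisor $E$ on or over $X$ with $A_{X,sD}(E)=\epsilon/2$.

Since $-K_X$ is semiample, there is a general $0\le B\sim_{\mathbb Q}-K_X$ such that $(X,sD+(1-s)B)$ is $\epsilon/2$-lc. Let $Y\to X$ be a $\mathbb Q$-factorial model that extracts only $E$ [BCHM], or the identity if $E$ lies on $X$. The crepant pullback $(Y,\Delta)$ satisfies the hypotheses of Lemma 8.1, and $E$ is a component of $\Delta$.

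Put $a=A_X(E)\ge\epsilon$. Then $\operatorname{ord}_ED=(a-\epsilon/2)/s$, and $tE\preceq-K_Y$ for
$$t=\operatorname{ord}_ED+1-a=\Big(a-\frac\epsilon2\Big)\Big(\frac1s-1\Big)+1-\frac\epsilon2\ge\frac{\epsilon}{2s}.$$
Lemma 8.1 gives (8.4), and hence assertion (2).

By Lemma 7.1 and (8.4), every local Cartier index $r$ on $X$ satisfies
$$r\,(-K_X)^n\le(nQ^2)^n\le Q^{3n}.$$
Taking $r=1$ gives the upper bound for the volume. Applying (8.3) to $N=-K_X$ gives $(-K_X)^n\ge Q^{-n(2n+2)}$, and therefore $r\le Q^{n(2n+5)}$. Assertions (1) and (3) now follow from (8.1). ∎
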